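\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand\tr{\operatorname{tr}}
\newcommand\Span{\operatorname{span}}
\newcommand\dist{\operatorname{dist}}
\newcommand\R{\mathbb{R}}
\newcommand\A{\mathcal A}
\newcommand\K{\mathcal K}
\renewcommand\P{\mathcal P}
\renewcommand\H{\mathcal H}
\newcommand\T{\mathcal T}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Hierarchical Riesz bases]{Hierarchical Riesz bases for the finite element de Rham complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a simplicial mesh in any dimension, we complete the Whitney forms to a single basis of the de Rham complex which is hierarchical in the polynomial degree and uniformly stable. The basis functions are supported on vertex macroelements, and the exterior derivative maps each of them to zero or to another one. Every space $\P_r\Lambda^k$ and $\P_r^-\Lambda^k$ is spanned by a subfamily. The Riesz bounds in $H\Lambda^k$ depend only on the dimension and the shape regularity of the mesh. Hence the high order part of the stiffness matrix has a condition number bounded independently of mesh size and degree, and the spaces of all degrees share one set of bounded local degrees of freedom. We also prove that no hierarchical basis can be well conditioned in both $H\Lambda^k$ and $L^2$.
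\end{abstract}

\maketitle

\section{Introduction}

The $p$-version of the finite element method is usually implemented with a hierarchical basis, so that raising the degree adds new shape functions and keeps the old ones. On an interval, the integrated Legendre polynomials are an ideal choice. They are local, their derivatives form the basis of the next space of the complex, and the high order part of the stiffness matrix is the identity. The purpose of this paper is to show that, with spectral equivalence in place of equality, such a basis exists for the whole de Rham complex on simplicial meshes of any dimension.

Let $\T$ be a simplicial mesh of a domain $\Omega\subset\R^n$, and let $\P_r\Lambda^k(\T)$ and $\P_r^-\Lambda^k(\T)$ be the two families of conforming finite element $k$-forms \cite{acta}. For $n=3$ these are the Lagrange, N\'ed\'elec, Raviart--Thomas and Brezzi--Douglas--Marini spaces. We construct local piecewise polynomial forms $\chi_\alpha$ and $\psi_\alpha=d\chi_\alpha$ such that every $u\in H\Lambda^k(\Omega)$ has a unique expansion
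\begin{equation}\label{expansion}
u=u_0+\sum_\alpha a_\alpha\psi_\alpha+\sum_\beta b_\beta\chi_\beta,\qquad u_0\in\P_1^-\Lambda^k(\T),
\end{equation}
and
\[
\|u\|_{H\Lambda}^2\simeq\|u_0\|_{H\Lambda}^2+\sum_\alpha a_\alpha^2+\sum_\beta b_\beta^2 .
\]
No polynomial degree enters the expansion, and each finite element space is obtained by truncating it.

The problem of choosing well conditioned shape functions was studied by Babu\v{s}ka, Griebel and Pitk\"aranta \cite{BGP}. For the standard tensor product hierarchical bases in dimension two or more, the condition number grows like a power of the degree \cite{HGK}, also after diagonal scaling \cite{MP}. On simplices, there are hierarchical bases adapted to the exact sequence \cite{SZ}, and biorthogonal systems \cite{HBS}. Better condition numbers have been obtained by preconditioning. Substructuring gives polylogarithmic bounds \cite{BCMP}, and overlapping vertex patches give uniform bounds in $H^1$ \cite{SMPZ}. The recent bases of Brubeck, Farrell, Kirby and Parker \cite{BFKP} have orthogonal interior functions, but are computed anew for each degree and are combined with patch solves. We know of no earlier local hierarchical basis with a uniform bound, even for $H^1$ on triangles.

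Our starting point is the bubble transform of Falk and Winther \cite{FW1,FW2,FW3}. They observed in \cite{FW2} that the splitting of a finite element form by its degrees of freedom depends strongly on the degree, and sought a splitting which does not. Their transform writes a form as a sum of local bubbles, is bounded in $L^2$, commutes with $d$, and in the version of \cite{FW3} preserves all the finite element spaces bubble by bubble. However, the sum is not direct, so the transform gives neither a basis nor projections. The expansion \eqref{expansion} is direct. It yields the degree independent degrees of freedom that motivated the transform, and a nested family of bounded cochain projections onto the spaces of all degrees.

The main difficulty is to remove the redundancy of the bubbles while keeping locality and all the degree filtrations. We first resolve the traces of closed forms by traces of smoother potentials, which can be split facet by facet. This gives a direct decomposition, not of the trace space itself, but of its sum with an auxiliary space. The auxiliary space has $O(r^{n-2})$ dimensions per facet in degree $r$, while each element gains of the order of $r^{n-1}$ interior bubbles in that degree. We can therefore place the auxiliary space among the interior bubbles. The same surplus is used once more to shrink the supports to vertex macroelements.

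The result is an existence theorem. We do not claim that the matrices are sparse within a macroelement or that the constants are small, and, as in \cite{FW2}, we impose no boundary conditions.

The paper is organized as follows. Section~\ref{sec:prelim} contains the notation and the main results. Section~\ref{sec:cut} gives a general formula for local cut-off operators, which is applied in three ways in Section~\ref{sec:three}. The basis is constructed in Section~\ref{sec:basis}, and Section~\ref{sec:mass} shows that it cannot also be stable in $L^2$. Two estimates used along the way are proved in Section~\ref{sec:bounds}.

\section{Preliminaries and the main results}\label{sec:prelim}

\subsection{Assumptions}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded polyhedral Lipschitz domain with a simplicial mesh $\T$. The diameter of an element $T$ is $h_T$, and $h=\max h_T$. Except in Section~\ref{sec:mass}, the words \emph{bounded} and \emph{constant}, and the symbols $\lesssim$ and $\simeq$, refer to constants that depend only on $n$ and the shape regularity constant of $\T$.

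We identify a simplex $f$ with its increasingly ordered set of vertex indices, and write $|f|$ for the number of vertices. A facet is a simplex of dimension $n-1$. The macroelement $\Omega_f$ is the union of the elements containing $f$. Its interior is homeomorphic to the open tangent cone of $\Omega$ at the barycenter of $f$. This cone is $\R^n$ or the strict epigraph of a Lipschitz function, so the interior of $\Omega_f$ is contractible, and its elements are connected through facets. Consequently, each macroelement consists of a bounded number of elements of comparable size.

\subsection{Notation}
The vertices are $x_i$, with barycentric coordinates $\lambda_i$, and $\Omega_i$ is the macroelement of $x_i$. For $e=(j_1,\dots,j_p)$ we use the Whitney form
\[
\phi_e=\sum_{l=1}^p(-1)^{l-1}\lambda_{j_l}\,d\lambda_{j_1}\wedge\dots\wedge\widehat{d\lambda_{j_l}}\wedge\dots\wedge d\lambda_{j_p}.
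\]
Let $\P\Lambda^k(\T)=\bigcup_r\P_r\Lambda^k(\T)$. These conforming piecewise polynomial forms are dense in $H\Lambda^k(\Omega)$, and all operators will first be defined on them. Recall that $u\in\P_r\Lambda^k$ belongs to $\P_r^-\Lambda^k$ exactly when its contraction with the position vector has degree at most $r$. Affine pullbacks preserve both families, $\P_1^-\wedge\P_r^-\subset\P_{r+1}^-$, and closed forms in $\P_{r+1}^-$ belong to $\P_r$; see \cite[Section 3]{acta}.

The $L^2$ norm is $\|\cdot\|$, and for integers $s\ge0$
\[
\|u\|_s^2=\sum_T\sum_{l=0}^s h_T^{2(l-s)}\|\nabla^lu\|_{L^2(T)}^2 .
\]
Only $s\le n+1$ will occur. An operator is \emph{local} if its value on an element depends only on the input within a bounded number of layers of elements. Estimates for local operators are proved after scaling the relevant elements to unit size, and then summed.

On each element $T$ we use the regularized Poincar\'e operator $P_T$ of Costabel and McIntosh \cite{CM}, transported from a reference simplex. It maps $\P_r\Lambda^k$ to $\P_{r+1}^-\Lambda^{k-1}$, satisfies $\|P_Tu\|_{s+1}\lesssim\|u\|_s$ on $T$, and
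\begin{equation}\label{poincare}
dP_Tu+P_Tdu=u .
\end{equation}
For $k=0$ we have $P_Tu=0$, and a weighted mean of $u$ must be subtracted on the right.

\subsection{The main results}

\begin{thm}\label{thm:main}
For $1\le k\le n$ there are index sets $\A^k$, integers $r(\alpha)\ge1$, and forms
\[
\chi_\alpha\in\P^-_{r(\alpha)+1}\Lambda^{k-1}(\T),\qquad \psi_\alpha=d\chi_\alpha\in\P_{r(\alpha)}\Lambda^k(\T),\qquad\alpha\in\A^k,
\]
with the following properties. Here $0\le k\le n$ and $\A^0=\A^{n+1}=\emptyset$, and $\alpha$ runs over $\A^k$ and $\beta$ over $\A^{k+1}$.
\begin{itemize}
\item[i)] Each pair $\chi_\alpha,\psi_\alpha$ is supported in one vertex macroelement.
\item[ii)] For every $r\ge1$,
\begin{align*}
\P_r\Lambda^k(\T)&=\P_1^-\Lambda^k(\T)\oplus\Span\{\psi_\alpha:r(\alpha)\le r\}\oplus\Span\{\chi_\beta:r(\beta)<r\},\\
\P_r^-\Lambda^k(\T)&=\P_1^-\Lambda^k(\T)\oplus\Span\{\psi_\alpha:r(\alpha)<r\}\oplus\Span\{\chi_\beta:r(\beta)<r\}.
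\end{align*}
\item[iii)] Every $u\in H\Lambda^k(\Omega)$ has a unique expansion \eqref{expansion}, and for all $\ell\ge h$
\begin{equation}\label{riesz}
\|u\|^2+\ell^2\|du\|^2\simeq\|u_0\|^2+\ell^2\|du_0\|^2+\sum_\alpha a_\alpha^2+\ell^2\sum_\beta b_\beta^2 .
\end{equation}
\item[iv)] The map $u\mapsto u_0$ is local. Each coefficient depends only on $u$ within a bounded number of layers of the macroelement in i).
\end{itemize}
\end{thm}

For any subset $A$ of $\bigcup_k\A^k$, let $\pi_Au$ be obtained from \eqref{expansion} by keeping $u_0$ and the terms with indices in $A$. Since $du=du_0+\sum b_\beta\psi_\beta$, we obtain the following at once.

\begin{cor}\label{cor}
The operators $\pi_A$ are local projections, uniformly bounded in the norms \eqref{riesz}, and
\[
d\pi_A=\pi_Ad,\qquad\pi_A\pi_{A'}=\pi_{A\cap A'} .
\]
On the range of $\pi_A$, the matrix of $(u,v)+\ell^2(du,dv)$ is spectrally equivalent to the block diagonal matrix formed by its Whitney block and the diagonal of the remaining block.
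\end{cor}

The ranges include the complex $\P_r^-\Lambda(\T)$, all the complexes that mix the two families, and complexes whose degree varies arbitrarily from one macroelement to another. By \cite[Theorem 3.8]{bulletin}, the mixed method for the Hodge Laplacian is uniformly stable on all of them, with a constant that also depends on $\Omega$. The block diagonal matrices of Corollary~\ref{cor} are then uniform preconditioners for it, in the sense of \cite{MW}.

The restriction on $\ell$ in \eqref{riesz} cannot be dropped, whatever weights are attached to the coefficients.

\begin{thm}\label{thm:mass}
Let $T$ be an $n$-simplex and $0\le k<n$. Consider a basis of $\P_r^-\Lambda^k(T)$ that contains a basis of $\P_l^-\Lambda^k(T)$ for each $1\le l\le r$. Let $\kappa_0$ and $\kappa_1$ be the condition numbers of its Gram matrices in $L^2$ and $H\Lambda^k$, each after an arbitrary diagonal scaling. Then $\kappa_0\kappa_1\ge cr^2$, where $c>0$ depends only on $T$.
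\end{thm}

\section{The cut-off operators}\label{sec:cut}

The formula of this section is a variant of the constructions in \cite{FW2,FW3}. We separate its algebraic part from the choice of averages, since three different choices will be needed.

\subsection{A formula on cubes}
Let $\K$ be the complex of all simplices of $\T$, the complex of its simplices of dimension less than $n$, or the boundary complex of one element $T$. In the last case we work on $T$ instead of $\Omega$. A \emph{cube} is a pair $(f,e)$ of disjoint, possibly empty, vertex sets with $f\cup e\in\K$. We write $e=(j_1,\dots,j_p)$ throughout. On the space $\R^f$ with coordinates $\lambda_i$, $i\in f$, let $\rho_f=1-\sum_{i\in f}\lambda_i$. The same symbol denotes the corresponding function on $\Omega$.

A \emph{datum} $\xi$ of degree $k$ assigns to each cube a polynomial $(k-p)$-form $\xi(f,e)$ on $\R^f$, with $\xi(\emptyset,e)=0$. Its cubical coboundary is
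\[
\delta\xi(f,e)=\sum_{l=1}^p(-1)^{l-1}\Big[\tr_{\{\lambda_{j_l}=0\}}\xi(f\cup j_l,e\setminus j_l)-\xi(f,e\setminus j_l)\Big].
\]
We call $\xi$ \emph{admissible} if the coefficients of $\xi(f,e)$ and of $(\delta\xi+(-1)^pd\xi)(f,e)$ are always divisible by $\rho_f^p$.

On $\R^{f\cup e}$, put $\mu_j=\lambda_j/\rho_f$ for $j\in e$, and
\[
\omega_e=(p-1)!\,\rho_f^{-p}\phi_e,\qquad\eta_e=d\omega_e=p!\,d\mu_{j_1}\wedge\dots\wedge d\mu_{j_p}.
\]
Thus $\omega_e$ is $(p-1)!$ times the Whitney form in the variables $\mu_j$. We set $\omega_\emptyset=0$ and $\eta_\emptyset=1$, and define
\begin{equation}\label{gamma}
\gamma(f,e)=\eta_e\wedge\xi(f,e)+\omega_e\wedge\delta\xi(f,e).
\end{equation}
For $\sigma\subset f\cup e$, let $L_\sigma:\Omega\to\R^{f\cup e}$ have the components $\lambda_i$ for $i\in\sigma$, and zero otherwise. For a form $\gamma$ on $\R^{f\cup e}$ we write
\begin{equation}\label{bracket}
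[\gamma]_{f,e}=\sum_{g\subset f}(-1)^{|f|-|g|}L_{g\cup e}^*\gamma,\qquad\text{and}\qquad K_{f,e}\xi=[\gamma(f,e)]_{f,e}.
\end{equation}
Note that $L_{g\cup e}^*\rho_f=\rho_g$.

\begin{lem}\label{lem:cube}
Let $\xi$ be admissible.
\begin{itemize}
\item[i)] The form $\gamma(f,e)$ is polynomial. The form $K_{f,e}\xi$ is conforming, and has zero trace on every simplex that does not contain $f\cup e$.
\item[ii)] Let $r\ge1$. If $\rho_{f'}^{-|e'|}\xi(f',e')$ is in $\P_r$, or in $\P_r^-$, for all cubes with $f'\cup e'\subset f\cup e$, then so are $\gamma(f,e)$ and $K_{f,e}\xi$. Each $K_{\emptyset,e}\xi$ is a Whitney form.
\item[iii)] On each simplex $\tau$ of top dimension in $\K$,
\[
\tr_\tau\sum_{(f,e)}K_{f,e}\xi=\tr_\tau L_\tau^*\xi(\tau,\emptyset).
\]
\end{itemize}
\end{lem}

\begin{proof}
For $p=0$ we have $\gamma=\xi$. For $p\ge1$,
\begin{equation}\label{gamma2}
\gamma=d(\omega_e\wedge\xi)+\omega_e\wedge(\delta\xi+(-1)^pd\xi),
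\end{equation}
which is polynomial by admissibility. It has zero trace on $\{\lambda_j=0\}$ for $j\in e$, as do $\omega_e$ and $\eta_e$. On a simplex where $\lambda_i=0$ for some $i\in f$, the terms of \eqref{bracket} for $g\setminus i$ and $g\cup i$ cancel. This proves i).

If $f=\emptyset$, then $\gamma$ is a constant multiple of $\phi_e$. Otherwise write $\rho=\rho_f$ and $d\lambda_e=d\lambda_{j_1}\wedge\dots\wedge d\lambda_{j_p}$. Then
\begin{equation}\label{gamma3}
\rho\gamma=p!\,(\rho\,d\lambda_e-d\rho\wedge\phi_e)\wedge\rho^{-p}\xi+(p-1)!\,\phi_e\wedge\rho^{1-p}\delta\xi .
\end{equation}
The first factor of each product is in $\P_1^-$. Hence $\rho\gamma$ is in $\P_{r+1}$ or $\P_{r+1}^-$, respectively. Division by the nonconstant affine function $\rho$ lowers the degree of this form, and of its contraction with the position vector, by one. This gives ii).

For iii), only cubes in $\tau$ contribute. We collect the terms of \eqref{bracket} with a fixed $g$. For $g=\tau$ we get the right hand side. For $g\ne\tau$, the functions $\mu_j=\lambda_j/\rho_g$, $j\in\tau\setminus g$, sum to one on $\tau$. Therefore $\eta_e=\sum_{j\in\tau\setminus g}\omega_{(j,e)}$, also for $e=\emptyset$. Fix a nonempty $e=(j_1,\dots,j_p)\subset\tau\setminus g$. The terms $\eta\wedge\xi$ contribute to the factor multiplying $\omega_e$ the sum
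\[
\sum_{l=1}^p(-1)^{l-1}\sum_{g\subset f\subset\tau\setminus(e\setminus j_l)}(-1)^{|f|-|g|}L_g^*\xi(f,e\setminus j_l).
\]
Splitting the inner sum according to whether $j_l\in f$, we find that this equals
\[
-\sum_{g\subset f\subset\tau\setminus e}(-1)^{|f|-|g|}L_g^*\delta\xi(f,e).
\]
It cancels the contribution of the terms $\omega_e\wedge\delta\xi$.
\end{proof}

\subsection{The average operators}\label{sec:average}
For $f\neq\emptyset$, $\lambda\in\R^f$ and $y\in\Omega_f$, let
\[
\Phi_f(\lambda,y)=\sum_{i\in f}\lambda_ix_i+\rho_f(\lambda)y,\qquad D_yv=\sum_{i\in f}v_i(x_i-y).
\]
If $\lambda_i\ge0$ and $\rho_f\ge0$, then $\Phi_f(\lambda,\cdot)$ maps every simplex containing $f$ into itself. Let $c$ be a $p$-current in $\Omega_f$, that is, a linear functional on piecewise smooth $p$-forms. All our currents are integrals over simplices that contain $f$, or over cubes inside them. For $u\in\P\Lambda^k(\T)$ define the polynomial $(k-p)$-form $R_{f,c}u$ by
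\[
(R_{f,c}u)_\lambda(v_1,\dots,v_{k-p})=\rho_f(\lambda)^p\,c\Big(y\mapsto u_{\Phi_f(\lambda,y)}(\cdot,\dots,\cdot,D_yv_1,\dots,D_yv_{k-p})\Big).
\]
This is the form $\Phi_f^*u$, integrated against $c$ in the variable $y$. Hence, with $\partial c(\alpha)=c(d\alpha)$,
\begin{equation}\label{stokes}
R_{f,c}\,du=R_{f,\partial c}u+(-1)^p\,dR_{f,c}u .
\end{equation}
Since $D_y\lambda=\Phi_f(\lambda,y)-y$, the operator $\rho_f^{-p}R_{f,c}$ preserves $\P_r$ and $\P_r^-$.

Suppose that $c(f,e)$, $f\ne\emptyset$, are $p$-currents in $\Omega_f$ with $c(f,\emptyset)(1)=1$ and
\begin{equation}\label{chain}
\partial c(f,e)=\sum_{l=1}^p(-1)^{l-1}\big[c(f\cup j_l,e\setminus j_l)-c(f,e\setminus j_l)\big].
\end{equation}
Then $\xi(f,e)=R_{f,c(f,e)}u$ satisfies $\delta\xi+(-1)^pd\xi=R_{f,c(f,e)}du$, by \eqref{stokes}. It is therefore admissible, and the right hand side in Lemma~\ref{lem:cube} iii) is $\tr_\tau u$. Relation \eqref{chain} corresponds to the equation for the weights $w_{e,f}$ in \cite{FW2}. One solution is integration over the cubes of the barycentric subdivision,
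\begin{equation}\label{canonical}
c^0_{f,e}(t)=\frac{\sum_{i\in f}x_i+\sum_{j\in e}t_jx_j}{|f|+\sum_{j\in e}t_j},\qquad t\in[0,1]^e .
\end{equation}
This solution gives unbounded operators, so we also need smooth ones.

Let $M$ be $\overline\Omega$ or $\partial T$, and let $m=\dim M$. Choose a smooth function $\vartheta$ that vanishes on $[0,1/(2n+2)]$ and is positive beyond. Let $\tilde\phi_\tau$ be the Whitney form $\phi_\tau$ with each $\lambda_i$ replaced by $\vartheta(\lambda_i)/\sum_j\vartheta(\lambda_j)$. This substitution is a map of $M$ that preserves every simplex, so it does not change the integrals of $m$-forms over $m$-simplices. Moreover, $\tilde\phi_\tau$ vanishes near $\{\lambda_i=0\}$ for $i\in\tau$. Let $C_p(f)$ be spanned by the currents
\[
\alpha\mapsto\int_M\tilde\phi_\tau\wedge\alpha,\qquad\tau\supset f,\quad\tau\not\subset\partial M,\quad\dim\tau=m-p .
\]
By Stokes' theorem, $\partial$ acts on them, up to normalization, as the simplicial coboundary. These cochains compute the compactly supported cohomology of the open star of $f$ in $M\setminus\partial M$, a contractible $m$-manifold. Thus every cycle in $C_p(f)$, $p\ge1$, and every $c\in C_0(f)$ with $c(1)=0$, is a boundary.

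We take $c(f,\emptyset)\in C_0(f)$ supported on one $m$-simplex $T(f)\supset f$, and solve \eqref{chain} in $C_p(f)$ by induction on $p$. This is possible because the right hand side is a cycle, with zero mass if $p=1$. Only finitely many incidence matrices occur, so the solutions can be chosen with bounded coefficients. We call these currents the \emph{smooth weights} on $M$.

\subsection{Two estimates}
The following lemmas are proved in Section~\ref{sec:bounds}. In both, the elements have unit size, and $\lambda(x)=(\lambda_i(x))_{i\in g}$. The case $t=1$ of the first is essentially the basic estimate of \cite{FW1,FW2}.

\begin{lem}\label{lem:M}
Let $g\ne\emptyset$ be a common subsimplex of the elements $T$ and $T'$, and let
\[
M_tv(x)=\int_{T'}\big|v\big(\Phi_g(t\lambda(x),y)\big)\big|\,dy .
\]
Then $\|M_tv\|_{L^2(T)}\lesssim\|v\|_{L^2(T')}$ for $0\le t\le1$.
\end{lem}

\begin{lem}\label{lem:scale}
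Let $\emptyset\ne g\subsetneq T$, let $U$ be $\Omega_g$ or one element containing $g$, and let $m\in\{0,1\}$. Suppose that each component of $Au$ on $T$ is a sum of a bounded number of terms
\[
a(x)\int_\tau\theta(y)\,u_I\big(\Phi_g(\lambda(x),y)\big)\,dy .
\]
Here $\tau\supset g$ is an element or a facet in $U$, and $u_I$ is a component of $u$ on an element of $U$ containing $\tau$. The function $\theta$ has bounded derivatives and vanishes near $\{\lambda_i=0\}$ for $i\in g$, and $|\nabla^la|\lesssim\rho_g^{m-l}$.

If $s\ge1$ and $A$ maps conforming piecewise polynomial forms of degree $s$ on $U$ to polynomials of degree $s+1$, then
\[
\|Au\|_{s+m,T}\lesssim\|u\|_{s,U}
\]
for all conforming $u$. If every $\tau$ is an element, the bound also holds for $s=0$.
\end{lem}

We apply Lemma~\ref{lem:scale} to each term of \eqref{bracket} on an element $T\supset f\cup e$. On $T$ we have $0\le\lambda_j\le\rho_g$ for $j\in e$. By \eqref{gamma3}, the terms of $K_{f,e}\xi$ are therefore of the stated form with $m=0$, when $\xi$ comes from smooth weights. The terms of $[\omega_e\wedge\xi(f,e)]_{f,e}$ are of this form with $m=1$. Each term is polynomial. The excluded cases are harmless. For $g=\emptyset$ the term has degree at most one, and its coefficients are integrals of $u$ against bounded weights. For $g=T$ it is $u$ itself.

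\section{Three decompositions}\label{sec:three}

\subsection{A homotopy and local potentials}
The decomposition in part i) below has the properties obtained in \cite{FW3}. We also need parts ii) and iii).

\begin{prop}\label{prop:H}
There are local operators $W$, $K_i$, $\H$ and $V_i$, where $i$ runs over the vertices, with the following properties.
\begin{itemize}
\item[i)] $I=W+\sum_iK_i$. The operators $W$ and $K_i$ commute with $d$, are bounded in $L^2$, and preserve $\P_r$ and $\P_r^-$ for $r\ge1$. The form $Wu$ is a Whitney form, and $K_iu$ is supported in $\Omega_i$.
\item[ii)] $I-W=d\H+\H d$, where $\H$ maps $\P_r\Lambda^k(\T)$ to $\P_{r+1}\Lambda^{k-1}(\T)$ and $\|\H u\|_{s+1}\lesssim\|u\|_s$ for $s\ge0$.
\item[iii)] If $u\in\P_r\Lambda^k(\T)$ is closed and $k\ge1$, then $K_iu=dV_iu$. Here $V_iu\in\P_{r+1}^-\Lambda^{k-1}(\T)$ is supported in $\Omega_i$, and $\|V_iu\|\lesssim\operatorname{diam}(\Omega_i)\|u\|_{L^2(\Omega_i)}$.
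\end{itemize}
\end{prop}

\begin{proof}
Use the smooth weights on $\overline\Omega$, and write $K_{f,e}u$ for $K_{f,e}\xi$. Let $W=\sum_eK_{\emptyset,e}$, and let $K_i$ be the sum of the $K_{f,e}$ for which $i$ is the first vertex of $f$.

For nonempty $f$ and $e$, put $\H_{f,e}u=[\omega_e\wedge R_{f,c(f,e)}u]_{f,e}$. Then \eqref{gamma2} reads $K_{f,e}=d\H_{f,e}+\H_{f,e}d$. The operator $K_{f,\emptyset}$ commutes with $d$, depends only on $u$ on $T(f)$, and annihilates constant functions. By \eqref{poincare}, the same identity therefore holds for $e=\emptyset$, with $\H_{f,\emptyset}=K_{f,\emptyset}P_{T(f)}$. Let $\H=\sum_{f\ne\emptyset}\sum_e\H_{f,e}$. Parts i) and ii) follow from Lemmas~\ref{lem:cube} and \ref{lem:scale}, where we take $U=T(f)$ for $\H_{f,\emptyset}$.

If $u$ is closed, so is $\gamma=\gamma(f,e)$ for $f\ne\emptyset$. Its cone potential
\[
(P_0\gamma)_\lambda=\int_0^1t^{k-1}\,\gamma_{t\lambda}\lrcorner\lambda\,dt
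\]
is in $\P_{r+1}^-$, satisfies $dP_0\gamma=\gamma$, and commutes with traces on coordinate subspaces. Thus $[P_0\gamma]_{f,e}$ is a potential of $K_{f,e}u$ supported in $\Omega_{f\cup e}$. At $tL_{g\cup e}(x)$ we still have $0\le\mu_j\le1$. By \eqref{gamma3}, the term of $[P_0\gamma]_{f,e}$ belonging to $g\neq\emptyset$ is therefore bounded pointwise by a constant times $\sum_{T'\supset f}\int_0^1M_tu\,dt$. The term for $g=\emptyset$ is bounded by the $L^1$ norm of $u$ on $\Omega_f$. Lemma~\ref{lem:M} and summation give iii).
\end{proof}

\subsection{Extension from the boundary of an element}
For $n\le3$, polynomial preserving extensions are known from \cite{MS,DGS}. The next result provides them in any dimension.

\begin{prop}\label{prop:X}
On each element $T$ there is a projection $X$ on polynomial forms that commutes with $d$ and satisfies $\tr_{\partial T}Xu=\tr_{\partial T}u$. On $n$-forms it is the mean value. For $k<n$, the form $Xu$ depends only on the traces of $u$ on the facets. If these are in $\P_r$ or $\P_r^-$, $r\ge1$, then so is $Xu$. Moreover, $\|Xu\|_s\lesssim\|u\|_s$ for $s\ge1$, and for $s=0$ if $u$ is closed and $k\ge1$.
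\end{prop}

\begin{proof}
For $k<n$, let $X=\sum K_{f,e}$, using the smooth weights on $\partial T$. Lemmas~\ref{lem:cube} and \ref{lem:scale}, with $U=T$, give the statements on traces and degrees, and the bounds for $s\ge1$. In particular $X^2=X$.

As in the previous proof, the terms with $f\ne\emptyset$ commute with $d$. They vanish on $n$-forms, and the remaining terms are Whitney forms. For $k\le n-2$, it follows that $dXu-Xdu$ is a Whitney form of degree less than $n$ with zero trace on $\partial T$, and so it vanishes. For $k=n-1$, the form $dXu$ is constant, and by Stokes' theorem it is the mean of $du$. Finally, $Xu=dXP_Tu$ for closed $u$, which gives the bound for $s=0$.
\end{proof}

Applied elementwise, $X$ maps $\P\Lambda^k(\T)$ to itself. If $u\in\P_r\Lambda^k(T)$ is closed, $k\ge1$ and $Xu=0$, then
\begin{equation}\label{bubble-pot}
u=dw,\qquad w=(I-X)P_Tu\in\P_{r+1}^-\Lambda^{k-1}(T),\qquad\|w\|\lesssim h_T\|u\| .
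\end{equation}
The form $w$ has zero trace on $\partial T$, and can be extended by zero.

\subsection{A direct splitting of traces}
We now give up commutation with $d$ in order to get a direct sum. Ordering the pieces of a domain to this end is an idea of Ciesielski and Figiel \cite{CF}. A scalar bubble transform in which each simplex takes its average from one chosen neighbor is used in \cite{LZ}.

\begin{prop}\label{prop:G}
Let $j<n$. For each facet $F$ there is a space $G_F^j\subset\P\Lambda^j(\T)$, supported in the elements that meet $F$, with the following properties.
\begin{itemize}
\item[i)] If $g\in G_F^j$ and $\tr_Fg\in\P_r$, $r\ge1$, then $g\in\P_r\Lambda^j(\T)$.
\item[ii)] The map $(g_F)\mapsto X\sum_Fg_F$ is a bijection from $\bigoplus_FG_F^j$ onto $X\P\Lambda^j(\T)$. The map and its inverse are local and preserve $\P_r$ for $r\ge1$. For $s\ge1$, they are bounded with respect to $(\sum_F\|g_F\|_s^2)^{1/2}$ and $\|\cdot\|_s$.
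\end{itemize}
\end{prop}

\begin{proof}
Color the facets with the integers $1,2,\dots$, using a bounded number of colors, so that facets with a common vertex have different colors. Let $\K$ consist of the simplices of dimension less than $n$. For $\sigma\in\K$, let $F(\sigma)$ be the facet of least color containing $\sigma$. On each facet fix a smooth weight $\theta_F$ of integral one, with compact support in its interior, transported from a reference simplex.

For a cube with $f\ne\emptyset$, let $F=F(f\cup e)$, let $c=c^0_{f,e}$ be given by \eqref{canonical}, and define
\begin{align*}
\bar u_\lambda&=\int_F\theta_F(y)\,(\tr_Fu)_{\Phi_f(\lambda,y)}\,dy,\\
\xi(f,e)_\lambda(v_1,\dots,v_{j-p})&=\rho_f^p\int_{[0,1]^e}\bar u_\lambda\big(\partial_1c,\dots,\partial_pc,D_{c(t)}v_1,\dots,D_{c(t)}v_{j-p}\big)\,dt .
\end{align*}
The first integral averages the coefficients of $\tr_Fu$. If $\bar u_\lambda$ is replaced by $(\tr_Fu)_{\Phi_f(\lambda,c(t))}$, we get the admissible datum $\xi^0$ associated with \eqref{canonical}. The two agree where $\rho_f=0$. Hence $(\xi-\xi^0)(f,e)$ is divisible by $\rho_f^{p+1}$. Consequently both $\delta(\xi-\xi^0)(f,e)$ and $d(\xi-\xi^0)(f,e)$ are divisible by $\rho_f^p$, and $\xi$ is admissible.

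Put $B_\sigma u=\sum_{f\cup e=\sigma}K_{f,e}\xi$. By Lemma~\ref{lem:cube}, the form $\sum_\sigma B_\sigma u$ has the same traces as $u$ on all facets. The form $B_\sigma u$ depends only on the traces of $u$ on the facets $F(\sigma')$, $\sigma'\subset\sigma$. It is in $\P_r$ if these traces are. By Lemma~\ref{lem:scale}, $B_\sigma$ is bounded in $\|\cdot\|_s$ for $s\ge1$.

Let $Q_F=\sum_{F(\sigma)=F}B_\sigma$, and let $I_q$ be the space of forms with zero trace on all facets of color at most $q$. Suppose that $F$ has color $q$ and $u\in I_{q-1}$. Then $B_\sigma u=0$ whenever $F(\sigma)$ has color less than $q$. Therefore $\tr_FQ_Fu=\tr_Fu$, and $Q_Fu$ depends only on $\tr_Fu$. On all other facets of color at most $q$, the trace of $Q_Fu$ vanishes, because they contain no $\sigma$ with $F(\sigma)=F$. Thus $Q_F$ is a projection on $I_{q-1}$. We let $G_F^j$ be its range, and i) follows.

Given $u=u_0$, define successively, with $F$ running over the facets of color $q$,
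\[
g_F=Q_Fu_{q-1},\qquad u_q=u_{q-1}-\sum_Fg_F\in I_q .
\]
After the last color, $u-\sum_Fg_F$ has zero trace on every facet, so $Xu=X\sum_Fg_F$. Induction on the color shows that the $g_F$ are determined by the traces of their sum. Since the number of colors is bounded, ii) follows.
\end{proof}

\section{Construction of the basis}\label{sec:basis}

\subsection{Closed forms}
Fix $1\le k\le n$. Let $Z$ be the space of closed forms in $\P\Lambda^k(\T)$, and let $Z_r=Z\cap\P_r\Lambda^k(\T)$. Then $Z_0$ is the space of closed Whitney forms. The main step is the following result.

\begin{prop}\label{prop:Z}
There are pairs $\chi_\alpha$, $\psi_\alpha=d\chi_\alpha$, with the degrees and supports of Theorem~\ref{thm:main}, such that the $\psi_\alpha$ with $r(\alpha)\le r$ form a basis of a complement of $Z_0$ in $Z_r$. For $z=z_0+\sum a_\alpha\psi_\alpha$, $z_0\in Z_0$, we have
\[
\|z\|^2\simeq\|z_0\|^2+\sum a_\alpha^2,\qquad\Big\|\sum a_\alpha\chi_\alpha\Big\|^2\lesssim h^2\sum a_\alpha^2,
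\]
and the $a_\alpha$ depend locally on $z$.
\end{prop}

We use the following terminology. A \emph{filtered space} is an inner product space $E$ which is the union of finite dimensional subspaces $E_0\subset E_1\subset\cdots$, called its levels. We put $\nu_r(E)=\dim E_r-\dim E_{r-1}$. Subspaces inherit the levels, and direct sums carry the $\ell^2$ norm. A map is \emph{controlled} if it is local and bounded and preserves every level. An isomorphism is controlled if its inverse is controlled as well.

Let $r_0\ge1$ be a constant to be fixed below, and write $\bar E=E/E_{r_0}$. A map between such quotients is called controlled if it is induced by a controlled map. When $E$ belongs to one facet or one element, we identify $\bar E$ with the orthogonal complement of $E_{r_0}$. This is the orthogonal sum of the spaces $E_r\ominus E_{r-1}$, $r>r_0$.

\begin{proof}[Proof of Proposition~\ref{prop:Z}]
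\emph{Step 1: a resolution of the traces.}
Let $N^k=XZ$, with the $L^2$ norm and the levels $N^k\cap Z_r$. For $0\le j<k$, let $N^j=X\P\Lambda^j(\T)$. We give $N^j$ and the spaces $G_F^j$ the norm $\|\cdot\|_{k-j}$, and let level $r$ consist of the forms of degree at most $r+k-j$. By Propositions~\ref{prop:H} and \ref{prop:X}, the maps
\[
d:N^j\to N^{j+1},\qquad X\H:N^{j+1}\to N^j
\]
are controlled. The operator $D=d+X\H$ on $\bigoplus_jN^j$ satisfies
\[
D^2=I-XW+(X\H)^2 .
\]
Here $XW$ maps into level zero, and $X\H$ is nilpotent. On the quotients, $D^2$ is therefore inverted by a finite Neumann series. As usual for a contractible complex, we conclude that $D$ is a controlled isomorphism
\[
\bar N^{k-1}\oplus\bar N^{k-3}\oplus\cdots\longrightarrow\bar N^k\oplus\bar N^{k-2}\oplus\cdots .
\]
Put $G_F^+=\bar G_F^{k-1}\oplus\bar G_F^{k-3}\oplus\cdots$ and $G_F^-=\bar G_F^{k-2}\oplus\bar G_F^{k-4}\oplus\cdots$. Proposition~\ref{prop:G} turns $D$ into a controlled isomorphism
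\begin{equation}\label{J}
J:\bigoplus_FG_F^+\longrightarrow\bar N^k\oplus\bigoplus_FG_F^- .
\end{equation}
For $w\in G_F^+$, the first component of $Jw$ is represented by $z(w)=dXw^{k-1}\in N^k$, where $w^{k-1}$ is the first component of $w$. We denote the other components of $Jw$ by $J_{F'}w\in G_{F'}^-$.

Let $\mathcal V_F$ be the set of vertices within a fixed distance of $F$ in the edge graph. We take this distance so large that $K_iz(w)=0$ for $i\notin\mathcal V_F$, and $J_{F'}w=0$ unless $F'\subset\mathcal V_F$. It is a constant independent of $r_0$. Choose a spanning tree of $\mathcal V_F$ in the edge graph, with a root.

\emph{Step 2: room among the interior bubbles.}
Let $Z_T$ be the space of closed polynomial $k$-forms on $T$ with $Xu=0$, extended by zero. By Proposition~\ref{prop:X},
\begin{equation}\label{split}
Z=N^k\oplus\bigoplus_TZ_T
\end{equation}
is a controlled isomorphism. The homogeneous polynomials of degree $r$ on a facet form a space of dimension $O(r^{n-2})$. Proposition~\ref{prop:G} i) therefore gives
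\[
\nu_r(G_F^\pm)\lesssim r^{n-2}.
\]
By Proposition~\ref{prop:X}, for $r\ge2$ the same bound holds for the range of $X$ on the closed forms of one element.

On the other hand, let $t_1,\dots,t_n$ be Cartesian coordinates. For homogeneous $q$ of degree $r+1$, the closed form $d(q\,dt_2\wedge\dots\wedge dt_k)$ has $\partial q/\partial t_1$ as one of its coefficients. This is an arbitrary homogeneous polynomial of degree $r$. Hence
\[
\nu_r(Z_T)\ge\binom{r+n-1}{n-1}-Cr^{n-2},\qquad r\ge2 .
\]

Assign to each $G_F^-$ an element containing $F$. For each edge $\varepsilon$ of the tree of $F$, assign to a separate copy of $G_F^+$ an element containing $\varepsilon$. Each element receives a bounded number of spaces. We now fix the constant $r_0$ so that, for $r>r_0$, the number $\nu_r(Z_T)$ is at least the sum of the numbers $\nu_r$ of the spaces assigned to $T$. We can then choose isometries
\[
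\iota_F:G_F^-\to\bar Z_T,\qquad\iota_{F,\varepsilon}:G_F^+\to\bar Z_T,
\]
each into the assigned element, which have mutually orthogonal ranges and map $E_r\ominus E_{r-1}$ into the corresponding summand of $\bar Z_T$. Let $Y_T$ be the orthogonal complement of their ranges in $\bar Z_T$. With $\bar U=\bar N^k\oplus\bigoplus_F\iota_FG_F^-$, relation \eqref{split} becomes
\begin{equation}\label{split2}
\bar Z=\bar U\oplus\bigoplus_{F,\varepsilon}\iota_{F,\varepsilon}G_F^+\oplus\bigoplus_TY_T ,
\end{equation}
and \eqref{J} becomes a controlled isomorphism $J:\bigoplus_FG_F^+\to\bar U$.

\emph{Step 3: reduction of the supports.}
For $w\in G_F^+$ and $i\in\mathcal V_F$, put
\[
J_{F,i}w=XK_iz(w)+\sum_{F'}\iota_{F'}J_{F'}w,
\]
where the sum is over the facets $F'$ whose first vertex is $i$. This form is supported in $\Omega_i$ and represents an element of $\bar U$. Since $\sum_iXK_iz(w)=z(w)-XWz(w)$, we have $\sum_iJ_{F,i}w=Jw$ in $\bar U$. Orient the edges of the trees, and define
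\[
S_{F,i}w=J_{F,i}w+\sum_{\varepsilon\ni i}\pm\,\iota_{F,\varepsilon}w,
\]
with the plus sign if $i$ is the head of $\varepsilon$ and the minus sign otherwise. This form is also supported in $\Omega_i$. Consider the map
\[
S:\bigoplus_F\bigoplus_{i\in\mathcal V_F}G_F^+\oplus\bigoplus_TY_T\to\bar Z,\qquad S\big((w_{F,i}),(y_T)\big)=\sum S_{F,i}w_{F,i}+\sum y_T .
\]
We replace the variables $w_{F,i}$ by the value $w_F$ at the root and the differences $w_{F,\varepsilon}$ along the oriented edges. The trees have bounded size, so this change of variables is a controlled isomorphism. With respect to \eqref{split2}, the three components of $S$ are now
\[
J\big((w_F)\big)+J'\big((w_{F,\varepsilon})\big),\qquad(\iota_{F,\varepsilon}w_{F,\varepsilon}),\qquad(y_T),
\]
where $J'$ is controlled. This system is block triangular. Hence $S$ is a controlled isomorphism.

In each summand $E$ of the domain of $S$, choose orthonormal bases of the spaces $E_r\ominus E_{r-1}$, $r>r_0$. Their images under $S_{F,i}$, or under the inclusion of $Y_T$, are the forms $\psi_\alpha$ with $r(\alpha)=r$. For each $r>r_0$, those with $r(\alpha)\le r$ give a basis of $Z_r/Z_{r_0}$. Their coefficients are local and bounded in $\ell^2$ by $\|z\|$. Conversely, $\|\sum a_\alpha\psi_\alpha\|^2\lesssim\sum a_\alpha^2$ by finite overlap.

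Each $S_{F,i}w$ is the sum of $K_iz(w)$ and of forms in the spaces $Z_T$, $T\subset\Omega_i$, because $XK_iz=K_iz-(I-X)K_iz$. Proposition~\ref{prop:H} iii) and \eqref{bubble-pot} give a potential of it which is linear in $w$, is supported in $\Omega_i$, and has norm $\lesssim h\|w\|$. It is in $\P_{r+1}^-$ if $w$ is in level $r$. For $Y_T$ we use \eqref{bubble-pot} directly. This defines the $\chi_\alpha$, and their bound follows by finite overlap.

\emph{Step 4: the degrees up to $r_0$.}
Here the classical construction suffices. For a simplex $f$ with $\dim f\ge k$, consider the closed $k$-forms of degree at most $r_0$ on $f$ with zero trace on $\partial f$, and with zero integral if $\dim f=k$. On a reference simplex, choose a basis of this space adapted to the degree. It contains no constant form. Each basis form of degree $r$ has a potential in $\P_{r+1}^-\Lambda^{k-1}(f)$ with zero trace on $\partial f$. This is \eqref{bubble-pot} on $f$, and is elementary on an edge.

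Extend the potential to $\chi_\alpha\in\P_{r+1}^-\Lambda^{k-1}(\T)$ by setting the degrees of freedom on all other simplices to zero \cite[Section 4]{acta}. Then $\chi_\alpha$ has zero trace on all simplices not containing $f$. Scale it so that $\psi_\alpha=d\chi_\alpha$ has norm one.

Given $z\in Z_r$, $r\le r_0$, subtract its Whitney interpolant, which is in $Z_0$. Then remove its traces on the simplices of dimension $k,k+1,\dots,n$ in turn. This gives a unique expansion in the $\psi_\alpha$ with $r(\alpha)\le r$, with local coefficients. Since $r_0$ is a constant, all the required bounds follow from scaling and equivalence of norms. For a general $z\in Z$, we apply this to the remainder in $Z_{r_0}$ left by Step 3.
\end{proof}

\subsection{General forms}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We take the pairs of Proposition~\ref{prop:Z} for $k=1,\dots,n$. Let $u\in\P\Lambda^k(\T)$, and expand $du=z_0+\sum b_\beta\psi_\beta$. For $k=n$ this expansion is empty. The form $u_1=u-\sum b_\beta\chi_\beta$ has derivative $z_0$, and
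\[
\|z_0\|^2+\sum b_\beta^2\simeq\|du\|^2,\qquad\|u_1\|\lesssim\|u\|+h\|du\| .
\]
Let $\Pi$ be the Whitney interpolant. It commutes with $d$ and is bounded in $L^2$ on $\P_1\Lambda^k(\T)$. The Whitney form $w=Wu_1+\Pi\H z_0$ satisfies
\[
dw=Wz_0+\Pi(z_0-Wz_0)=z_0,\qquad\|w\|\lesssim\|u\|+h\|du\| .
\]
Thus $z=u_1-w$ is closed. For $k\ge1$ we expand $z=z_0'+\sum a_\alpha\psi_\alpha$, and for $k=0$ the form $z=z_0'$ is constant. This gives \eqref{expansion} with $u_0=w+z_0'$, and
\[
\|u_0\|^2+\sum a_\alpha^2\lesssim\|u\|^2+h^2\|du\|^2,\qquad du_0=z_0 .
\]
Hence the right side of \eqref{riesz} is bounded by the left side. The reverse bound follows from Proposition~\ref{prop:Z} and $h\le\ell$. A finite expansion of zero is trivial, as we see by applying $d$ and using Proposition~\ref{prop:Z} twice. All steps are local, so iii) and iv) follow by density.

If $u$ is in $\P_r\Lambda^k(\T)$ or $\P_r^-\Lambda^k(\T)$, then $du$ has degree at most $r-1$. Only $\beta$ with $r(\beta)<r$ occur, and these $\chi_\beta$ are in $\P_r^-$. The closed form $z$ is therefore in the same space as $u$. It has degree at most $r$ in the first case, and at most $r-1$ in the second. This proves ii).
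\end{proof}

\section{The mass matrix}\label{sec:mass}

In this section the constants depend only on $T$.

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
We first show that for $\varphi\in\P_l^-\Lambda^k(T)$ and $l\ge2$,
\begin{equation}\label{dist}
\dist_{H\Lambda}\big(\varphi,\P_{l-1}^-\Lambda^k(T)\big)\lesssim l\,\|\varphi\| .
\end{equation}
Place the origin in the interior of $T$. Let $O_l$ be the space of scalar polynomials of degree at most $l$ that are orthogonal to all lower degrees. For $q\in O_l$, the polynomial $x\cdot\nabla q-lq$ has lower degree. With $\nu$ the outer normal, the divergence theorem gives
\[
\int_{\partial T}q^2\,x\cdot\nu=(n+2l)\|q\|^2 .
\]
Let $v$ be a scalar polynomial of degree at most $l$, with component $v'$ in $O_l$, and let $q\in O_{l-1}$. Then
\[
|(\partial_iv,q)|=|(\partial_iv',q)|=\Big|\int_{\partial T}v'q\,\nu_i\Big|\lesssim l\,\|v\|\,\|q\| .
\]
Hence we can write $d\varphi=y+y'$, with $y$ of degree at most $l-2$ and $\|y'\|\lesssim l\|\varphi\|$. The form $P_Ty$ is in $\P_{l-1}^-\Lambda^k(T)$, and
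\[
\varphi-P_Ty=(\varphi-P_Td\varphi)+P_Ty' .
\]
By \eqref{poincare}, the first term is closed and has norm $\lesssim\|\varphi\|$. The second has $H\Lambda$ norm $\lesssim\|y'\|$. This proves \eqref{dist}.

Let $\{\varphi_\alpha\}$ be the given basis. There are weights $s_\alpha,t_\alpha>0$ such that, for all $u=\sum c_\alpha\varphi_\alpha$,
\[
\sum c_\alpha^2s_\alpha^2\le\|u\|_{H\Lambda}^2\le\kappa_1\sum c_\alpha^2s_\alpha^2,\qquad\sum c_\alpha^2t_\alpha^2\le\|u\|^2\le\kappa_0\sum c_\alpha^2t_\alpha^2 .
\]
The number $s_\alpha$ is at most the $H\Lambda$ distance from $\varphi_\alpha$ to the span of the other basis functions. By \eqref{dist}, or by equivalence of norms for Whitney forms, we have $s_\alpha\lesssim r\|\varphi_\alpha\|\le r\kappa_0^{1/2}t_\alpha$. Therefore
\begin{equation}\label{markov}
\|u\|_{H\Lambda}^2\lesssim\kappa_0\kappa_1r^2\|u\|^2,\qquad u\in\P_r^-\Lambda^k(T).
\end{equation}
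Let $q$ be the reproducing kernel at $0$ of the polynomials of degree less than $r$ in $L^2(0,1)$. Then $q(0)=r^2$ and $\|q\|=r$. From $q(0)^2\lesssim\|q\|^2+\|q\|\,\|q'\|_{L^2(0,1/2)}$ we get $\|q'\|_{L^2(0,1/2)}\gtrsim r^3$ for large $r$. The form $u=q(\lambda_1)\,d\lambda_2\wedge\dots\wedge d\lambda_{k+1}$ thus satisfies $\|du\|\gtrsim r^2\|u\|$, and \eqref{markov} gives the result. For bounded $r$ there is nothing to prove.
\end{proof}

\section{Bounding the operator norms}\label{sec:bounds}

It remains to prove the two lemmas of Section~\ref{sec:cut}.

\begin{proof}[Proof of Lemma~\ref{lem:M}]
For $t\le1/2$, the map $y\mapsto\Phi_g(t\lambda,y)$ is a homothety of $T'$ into itself with ratio at least $1/2$. Hence $M_tv\lesssim\|v\|_{L^1(T')}$. Let $t\ge1/2$. If $g=T$, then $\Phi_g(t\lambda(x),y)=tx+(1-t)y$, and the bound follows from Minkowski's inequality.

Otherwise let $a=n-|g|\ge0$ and $\rho=\rho_g$, and let $\Sigma=\{\lambda\in\R^g:\lambda_i\ge0,\ \rho(\lambda)\ge0\}$. The points of $T'$ are the points $\Phi_g(\lambda,q)$, with $\lambda\in\Sigma$ and $q$ in the face opposite to $g$. The volume element is a multiple of $\rho(\lambda)^a\,d\lambda\,dq$, and the same holds on $T$. The function $V(\lambda)=\int|v(\Phi_g(\lambda,q))|\,dq$ has norm $\lesssim\|v\|_{L^2(T')}$ in $L^2(\Sigma,\rho^a)$. Moreover, $M_tv(x)\simeq V^*(t\lambda(x))$, where
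\[
V^*(\lambda)=\int_\Sigma V\big(\lambda+\rho(\lambda)\mu\big)\rho(\mu)^a\,d\mu .
\]
For fixed $\mu$, the map $\lambda\mapsto\lambda+\rho(\lambda)\mu$ has Jacobian $\rho(\mu)$ and multiplies $\rho$ by $\rho(\mu)$. Minkowski's inequality gives
\[
\|V^*\|_{L^2(\rho^a)}\le\|V\|_{L^2(\rho^a)}\int_\Sigma\rho(\mu)^{(a-1)/2}\,d\mu\lesssim\|V\|_{L^2(\rho^a)} .
\]
Finally, $\rho(\lambda)\le\rho(t\lambda)$, so the dilation by $t\in[1/2,1]$ is bounded on $L^2(\Sigma,\rho^a)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
Write $\rho=\rho_g$ and $\Phi=\Phi_g(\lambda,\cdot)$. For a smooth function $v$ on $\tau$ and $i\in g$,
\[
\frac{\partial}{\partial\lambda_i}\int_\tau\theta\,(v\circ\Phi)\,dy=\frac1\rho\int_\tau\theta\,(x_i-y)\cdot\nabla_y(v\circ\Phi)\,dy=-\frac1\rho\int_\tau\operatorname{div}_y\big(\theta\,(x_i-y)\big)\,(v\circ\Phi)\,dy .
\]
There is no boundary term. Indeed, $x_i-y$ is tangent to every face of $\tau$ that contains $x_i$, and $\theta$ vanishes near the remaining one. Repeating this, we obtain for any piecewise smooth $v$
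\begin{equation}\label{pointwise}
|\nabla^lAv(x)|\lesssim\rho(x)^{m-l}\sum\int_\tau|v_I\circ\Phi|\,dy,\qquad\lambda=\lambda(x),
\end{equation}
where the sum is over the terms of $A$. For $s=0$, the result now follows from Lemma~\ref{lem:M}.

Let $s\ge1$, fix an interior point $x$ of $T$, and put $m_l(x)=\int_U|(\nabla^lu)\circ\Phi|\,dy$, with derivatives taken elementwise. Since $\Phi$ is a homothety that maps each simplex containing $g$ into itself, the form with components $u_I\circ\Phi$ is conforming on $U$. By the Bramble--Hilbert lemma, it has an elementwise polynomial approximation of degree less than $s$, with error $\lesssim\rho^sm_s(x)$ in the broken $W^{s,1}$ norm. By the trace inequality, the jumps of the traces of this approximation satisfy the same bound. They can be removed by a polynomial correction of the same size. The constant is uniform because, in barycentric coordinates, this is one of finitely many linear systems.

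Undoing the homothety, we get a conforming piecewise polynomial form $q$ on $U$, of degree less than $s$ and depending on $x$, such that
\begin{equation}\label{BH}
\|(u-q)\circ\Phi\|_{W^{s,1}(U)}\lesssim\rho^sm_s(x)
\end{equation}
in the broken norm. By \eqref{pointwise} and the trace inequality,
\[
|\nabla^lA(u-q)(x)|\lesssim\rho^{m+s-l}m_s(x)\le m_s(x),\qquad l\le s+m .
\]
By \eqref{BH}, the integral of $|(\nabla^lq)\circ\Phi|$ over $U$ is $\lesssim m_l(x)+m_s(x)$ for $l<s$. Taylor's formula on each element then gives $\|q\|_{L^\infty(U)}\lesssim\sum_{l\le s}m_l(x)$. The form $Aq$ is a polynomial of bounded degree, and by \eqref{pointwise} it is bounded on $T$ by a constant times $\|q\|_{L^\infty(U)}$. So are all its derivatives. Altogether,
\[
\sum_{l\le s+m}|\nabla^lAu(x)|\lesssim\sum_{l\le s}m_l(x),
\]
and Lemma~\ref{lem:M} completes the proof.
\end{proof}

\end{document}
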